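# NIP homogeneous structures are finitely bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every NIP structure homogeneous in a finite relational language is finitely bounded. Hence there are only countably many such structures, as Simon conjectured. Their theories are quasi-finitely axiomatizable, and are finitely axiomatizable exactly when they are distal. The proof uses Walker's method of inserting several elements simultaneously into an indiscernible sequence.

## 1. Introduction

A countably infinite structure is *finitely homogeneous* if it is homogeneous in a finite relational language. It is *finitely bounded* if its age is defined by finitely many forbidden substructures.

Henson [He] constructed $2^{\aleph_0}$ homogeneous digraphs. Simon [S4, Introduction] conjectured that there are only countably many NIP finitely homogeneous structures, up to bi-interpretability. His Conjecture 8.1 further predicts that they are quasi-finitely axiomatizable up to bi-interpretability, and that the non-distal ones are not finitely axiomatizable.

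The best previous results assume more than NIP.

- The stable case follows from work of Lachlan [La] and Hrushovski [Hr].
- Simon proved that distal finitely homogeneous structures are finitely axiomatizable [S4, Theorem 8.3].
- Onshuus and Simon [OS] proved countability for rosy NIP finitely homogeneous structures, which include those in binary languages.
- Bodor [Bo] proved finite boundedness, up to interdefinability, under a restriction on orbit growth.

Already the dense infinitely branching tree is neither distal nor rosy. We remove the extra hypotheses. Throughout, **$M$ is finitely homogeneous and NIP**, $T=\operatorname{Th}(M)$, and acl is computed in $T^{eq}$.

**Theorem A.**

1. $M$ is finitely bounded. Consequently $T$ is decidable, and each finite relational language has only countably many NIP homogeneous structures up to isomorphism.
2. $T$ is quasi-finitely axiomatizable: it is axiomatized by one sentence and finitely many schemes, each saying that all members of a $\emptyset$-definable family of interpretable sets are infinite.

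Adding finitely many imaginary sorts gives a bi-interpretable structure in which the sets in (2) are definable.

**Theorem B.** The following are equivalent:

1. $T$ is distal.
2. $T$ is finitely axiomatizable.
3. No strongly minimal set is definable with parameters in $M^{eq}$.

Both results rest on a structure theorem.

**Theorem C.** For every $\ell$ there is $k$ with the following property. For every $a\in M^\ell$ and finite $B\subseteq M$, there is $C\subseteq B$ with $|C|\le k$ such that, for all $a'\equiv_C a$,
$$a'\equiv_B a\iff \operatorname{acl}(a'C)\cap\operatorname{acl}(B)=\operatorname{acl}(C).$$

We do not settle the other parts of Simon's Conjecture 8.1, which concern interpretability in a distal finitely homogeneous structure and the action of $\operatorname{Aut}(M)$ on types.

**Method.** Walker [W] measures a theory by how many insertions into an indiscernible sequence must be checked together, and observes that arity bounds this number. His Base Change Lemma lets us reduce the number to two. The obstructions to insertion then form a graph. We show that this graph is the intersection graph of a family of finite sets, and that the points of these sets, apart from the cuts themselves, are imaginaries. Thus every failure of distality comes from a shared imaginary.

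The amplification in Section 3 is an NIP counterpart of Tong's argument for simple theories [T]. Theorem C is in the spirit of Simon's type decomposition [S3]. Section 6 adapts the uniformity argument of Chernikov and Simon [CS], and the proof of Theorem A(1) adapts [S4, Theorem 8.3]. The use of teaching dimension to isolate types comes from [BKS].

## 2. Preliminaries

Fix $m\ge2$ bounding the arities of the language, and a monster model $\mathcal U$. The theory $T$ is $\omega$-categorical and eliminates quantifiers. So types are determined by *literals* (atomic or negated atomic formulas), each involving at most $m$ elements.

Tuples are real unless stated otherwise. For a finite set $S$ of sorts of $T^{eq}$, let $\operatorname{acl}_S(B)$ be the part of $\operatorname{acl}(B)$ in those sorts. For finite $B$, its size is bounded in terms of $S$ and $|B|$. In fixed sorts, "$x\in\operatorname{acl}(y)$" and "$x\equiv_yx'$" are formulas.

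For $C\subseteq B$, call $a$ *free from $B$ over $C$* if $\operatorname{acl}(aC)\cap\operatorname{acl}(B)=\operatorname{acl}(C)$. Freeness is transitive along $C\subseteq C'\subseteq B$. By Neumann's lemma, every type over $C$ has a realization free from $B$ over $C$. This also holds for imaginaries.

A *sequence* will mean a nonconstant indiscernible sequence $I=(b_q)_{q\in Q}$ of finite tuples, with $Q$ countable, dense and without endpoints. Let $\overline Q\cong\mathbb R$ be the completion of $Q$. A *cut* is an element of $\overline Q\setminus Q$.

A *vertex* is a pair $(r,v)$, usually written $v$, such that $r$ is a cut and $I$ remains indiscernible when $v$ is placed at $r$. A family of vertices in distinct cuts *inserts over $D$* if placing all of them gives a $D$-indiscernible sequence. We omit $D$ when it is empty.

A finite family $(r_i,v_i)_i$ in distinct cuts is *generic over $E$* if each formula over $IE$ holds of $(v_i)_i$ exactly when it holds of $(b_{q_i})_i$ for all $q_i<r_i$ sufficiently close to $r_i$.

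We use four published results.

**Fact 2.1** (Shrinking of indiscernibles [S2], applied to the finitely many atomic formulas). For a sequence $I$ and finite tuple $d$, there is a set of at most $\beta$ *breakpoints* in $\overline Q$ such that $\operatorname{tp}(b_{q_1}\dots b_{q_n}/d)$ depends only on the order type of $\bar q$ over the breakpoints. The bound $\beta$ depends only on $|d|$ and $|b_q|$.

**Fact 2.2** (Base Change Lemma [W], applied in $T_D$). Suppose every proper subfamily of $(v_1,\dots,v_n)$ inserts over $D$, where $n\ge2$ and the cuts are distinct. For every small $E$ there is $\bar v'\equiv_{DI}\bar v$ all of whose proper subfamilies are generic over $E$.

**Fact 2.3** (The $(p,q)$-theorem [Ma]; see [CS]). For every NIP formula $\chi(y;z)$ there are $p,t$ with the following property. Let $X$ be finite and let $Z$ be a set of parameters. If any $p$ elements of $X$, allowing repetitions, satisfy a common $\chi(y;z)$ with $z\in Z$, then $t$ such instances cover $X$.

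**Fact 2.4** ([CCT]). Every nonempty finite set system has a member distinguished from all the others by its trace on a set whose size is bounded in terms of the VC-dimension.

By Fact 2.1, every cut has a vertex generic over any given small set. We also have:

- **(G1)** If $F$ inserts over $D$, and $F'$ lies in other cuts and is generic over $DF$, then $F\cup F'$ inserts over $D$.
- **(G2)** If a countable family $F$ inserts and $d$ is a finite tuple, then all but at most $\beta$ members of $F$ are individually generic over $d$.

For (G1), replace $F'$ in any given formula by nearby terms of $I$. For (G2), apply Fact 2.1 to $I$ with $F$ inserted.

## 3. Pairwise insertion suffices

**Lemma 3.1.** Let $n\ge2$. If $(v_1,\dots,v_n)$ inserts, and each proper subfamily inserts over $D$, then the whole family inserts over $D$.

*Proof.* We begin with an observation.

$(*)$ A minimal non-inserting family $F$ with $|F|\ge3$ yields a counterexample to the lemma of size $|F|-1$.

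Indeed, let $(r,v)$ be the leftmost member of $F$. A subfamily $F'\subseteq F\setminus\{v\}$ inserts into $I_{>r}$ over $I_{<r}v$ exactly when $F'\cup\{v\}$ inserts into $I$. So $F\setminus\{v\}$ is a counterexample for $I_{>r}$.

In any counterexample, some literal $\theta$ over $D$ holds on increasing tuples from $I$ but fails on an increasing tuple $w$ from the enlarged sequence. The literal must involve every $v_i$, so $n\le m$. Choose a counterexample with $n$ maximal, over all $I$ and $D$.

Take open intervals $U_0<U_1<\cdots$. Order automorphisms of $I$ are elementary over $D$. So each $U_j$ contains a copy $\bar v^j$ of the counterexample, together with its witness $w^j$. Call $\bar v^j$ a *block*. By Fact 2.2, arrange successively that every proper subfamily of each block is generic over the earlier blocks.

For each $s\le n$, the family $(v_s^i)_{i<\omega}$ inserts by (G1). By (G2), for each $j$ at most $n\beta$ earlier blocks contain a vertex that is not generic over $\bar v^j$. Ramsey's theorem lets us pass to infinitely many blocks for which there are no such exceptions. Now any block together with one vertex of an earlier block inserts.

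The union of all the blocks does not insert. Otherwise, interleaving the $w^j$ with tuples from $I$ would give an indiscernible sequence on which $\theta$ alternates infinitely often.

Let $F$ be a minimal non-inserting subfamily of this union. It is finite. By (G1), it contains all of the last block that it meets. It must also contain at least two earlier vertices. Hence $|F|\ge n+2$, and $(*)$ contradicts the maximality of $n$. ∎

**Proposition 3.2.** If vertices in distinct cuts insert pairwise, and each inserts over $D$, then they insert simultaneously over $D$.

*Proof.* By $(*)$ and Lemma 3.1, they insert over $\emptyset$. Now apply Lemma 3.1 inductively to finite subfamilies. ∎

## 4. The insertion graph

Fix a sequence $I$. Let $V$ be its set of vertices and $V_r$ the set of vertices in the cut $r$. Two vertices are *adjacent* if they lie in the same cut or do not insert together. In particular, adjacency is reflexive. Write $\Gamma(v)$ for the set of neighbours of $v$. A set is *independent* if its distinct members are nonadjacent.

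Call a finite tuple $d$ *admissible* if $I$ is indiscernible over $d$. For such $d$, let $\Delta(d)$ be the set of vertices that do not insert over $d$. Thus $\Delta(\emptyset)=\emptyset$.

Let $G$ be the group of automorphisms of $\mathcal U$ inducing an order automorphism of $I$. It acts on the graph. Write $G_d$ for the stabilizer of $d$. For admissible $d$ we have three properties.

- **(P1)** Independent subsets of $\Gamma(v)$, and of $\Delta(d)$, have bounded finite size.
- **(P2)** Two finite independent tuples outside $\Delta(d)$ whose cuts have the same order type are conjugate under $G_d$. If their cuts are equal, they are conjugate over $Id$.
- **(P3)** Let $F\sqcup F'$ be finite, independent and disjoint from $\Delta(d)$. There are $\sigma_j\in G_d$, for $j<\omega$, fixing $F$ pointwise, such that no member of $\sigma_iF'$ is adjacent to a member of $\sigma_jF'$ for $i\ne j$.

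Independent sets insert by Proposition 3.2, so (P1) follows from (G1) and (G2). In (P2), both enlarged sequences are $d$-indiscernible, so a suitable order isomorphism between them is elementary over $d$. For (P3), successively choose generic vertices in new cuts near those of $F'$, and apply (P2).

For $X\subseteq V$, call a clique $Y$ *$X$-large* if, for every finite $F\subseteq V\setminus Y$, some member of $Y\cap X$ has no neighbour in $F$. An *atom* is a $V$-large clique. Atoms are maximal cliques. Each $V_r$ is an atom, as generic vertices show. All other atoms are called *proper*.

**Lemma 4.1.** Let $Y_1,\dots,Y_n$ be distinct atoms, with $Y_i$ being $X_i$-large. Let $F$ be finite and disjoint from them. There are independent $y_i\in Y_i\cap X_i$ with no neighbours in $F$, such that $y_i\notin Y_j$ for $i\ne j$.

*Proof.* Choose the $y_i$ successively. Make $y_i$ nonadjacent to $F$, to the earlier choices, and to one vertex of $Y_j\setminus Y_i$ for each $j\ne i$. The last condition ensures $y_i\notin Y_j$, so the construction can continue. ∎

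In particular, no atom is covered by finitely many other atoms.

By (P2), $G$ is transitive on $V$. Let $\kappa<\omega$ be the maximum size of an independent subset of $\Gamma(v)$.

**Lemma 4.2.** Every vertex lies in exactly $\kappa$ atoms. Two vertices are adjacent exactly when they share an atom.

*Proof.* Fix $v$ and independent $v_1,\dots,v_\kappa\in\Gamma(v)$. Apply (P3) with $F=\{v_1\}$ and $F'=\{v_2,\dots,v_\kappa\}$. All the $\sigma_jv$ lie in $\Gamma(v_1)$. By (P1) and Ramsey's theorem, we may assume they are pairwise adjacent.

Fix a nonprincipal ultrafilter on $\omega$, and put
$$Y=\{u:\ u\text{ is adjacent to }\sigma_jv\text{ for almost all }j\}.$$
This set contains $v_1$ and every $\sigma_jv$.

Suppose $u,u'\in Y$ are nonadjacent. Each is adjacent to at most $\kappa$ members of $\bigcup_j\sigma_jF'$. Hence, for some $j$, the set $\{u,u'\}\cup\sigma_jF'$ is an independent subset of $\Gamma(\sigma_jv)$ of size $\kappa+1$. This is impossible, so $Y$ is a clique.

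Given finitely many vertices outside $Y$, almost every $\sigma_jv$ is adjacent to none of them. Thus $Y$ is an atom, and $\sigma_0^{-1}Y$ is an atom containing $v$ and $v_1$.

Repeating this for each $v_i$ gives $\kappa$ distinct atoms through $v$. By Lemma 4.1, a further atom through $v$, or a neighbour of $v$ outside these atoms, would give $\kappa+1$ independent neighbours of $v$. ∎

For admissible $d$, let $\operatorname{At}(d)$ be the set of $\Delta(d)$-large atoms.

**Lemma 4.3.** The set $\operatorname{At}(d)$ is finite, its members are proper, and its union is $\Delta(d)$.

*Proof.* Finiteness follows from Lemma 4.1 and (P1). Note that $G_d$ permutes $\operatorname{At}(d)$.

If $v\notin\Delta(d)$, then (P3) gives infinitely many independent $G_d$-conjugates of $v$. They cannot all lie in finitely many cliques. Hence $v\notin\bigcup\operatorname{At}(d)$. Since every $V_r$ contains a vertex outside $\Delta(d)$, the members of $\operatorname{At}(d)$ are proper.

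Conversely, suppose that $v\in\Delta(d)$ and that none of its atoms $Y_1,\dots,Y_\kappa$ is $\Delta(d)$-large. Then each is $(V\setminus\Delta(d))$-large. Choose independent $v_i\in Y_i\setminus\Delta(d)$, and apply (P3) with $F=\emptyset$ and $F'=\{v_1,\dots,v_\kappa\}$.

Every atom through $\sigma_jv$ meets $\sigma_jF'$. So the vertices $\sigma_jv\in\Delta(d)$ pairwise share no atom. This contradicts (P1). ∎

## 5. Proper atoms are imaginaries

**Lemma 5.1.** For cuts $r<s$, adjacency on $V_r\times V_s$ is defined by a formula over $I$.

*Proof.* Let $v\in V_r$ and $w\in V_s$ be adjacent.

*Claim.* Let $u$ be a cut between $r$ and $s$. If $J\subseteq I_{<u}$ has at least $m$ terms on each side of $r$, then $v,w$ do not insert together into $J+I_{>u}$.

Delete from $I$ the finitely many terms whose indices are breakpoints of $vw$, obtaining $I^-$. If $v,w$ inserted together into $I^-$, then Proposition 3.2, applied to them and the deleted terms, would show that they insert into $I$. So their failure to insert is witnessed by a literal using no breakpoint indices.

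Let $\bar q$ list the at most $m$ indices in $Q_{<u}$ used by this literal. Let $\Omega$ be the set of tuples from $Q$ with the same order type as $\bar q$ over $\{r,u\}$. Working in the graph of the sequence $I_{>u}$, put
$$X=\{\bar q'\in\Omega:\ w\in\Delta(vb_{\bar q'})\}.$$
Each $vb_{\bar q'}$ is admissible for $I_{>u}$. Since $\bar q$ avoids the breakpoints, $X$ contains a neighbourhood of $\bar q$.

Fix all coordinates of a tuple in $\Omega$ except one, and let that coordinate $t$ range over its allowed interval. The resulting tuples $d_t=vb_{\bar q'}$ are indiscernible over $I_{>u}$. Therefore, for distinct $t_i$, the finite number
$$|\operatorname{At}(d_{t_1})\cap\dots\cap\operatorname{At}(d_{t_n})|$$
depends only on $n$. It is eventually constant in $n$. Hence an atom belonging to infinitely many $\operatorname{At}(d_t)$ belongs to all of them. Since $w$ lies in finitely many atoms, Lemma 4.3 shows that if $w\in\Delta(d_t)$ for infinitely many $t$, then this holds for all $t$.

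It follows that the interior of $X$ is closed under changing one coordinate within $\Omega$. Such changes connect $\Omega$, so $X=\Omega$. Choosing $\bar q'$ among the indices of $J$ proves the claim.

Now let $\beta$ bound the number of breakpoints of a pair of vertices. In each of the three regions determined by $r,s$, fix $\beta+1$ disjoint open intervals. Let $E$ consist of $m$ terms of $I$ from each interval. This choice does not depend on $v,w$.

Given adjacent $v,w$, choose in each region one of these intervals containing no breakpoint of $vw$. Call the corresponding subsequences $J_0,J_1,J_2$. Take $u$ inside $J_1$. Apply the claim, and then apply its mirror image to the resulting sequence. We find that $v,w$ do not insert together into $J_0+J_1+J_2$. By Fact 2.1, the parameters of a witnessing literal can be moved into $E$.

Thus $v,w$ are adjacent exactly when $E\cup\{v,w\}$, listed in order, does not have the type of an increasing tuple from $I$. This is a formula. ∎

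**Lemma 5.2.** Every proper atom $Y$ has a *code*: an imaginary $c$ such that, for $\sigma\in\operatorname{Aut}(\mathcal U/I)$,
$$\sigma c=c\iff\sigma Y=Y.$$
Moreover, $Y$ meets infinitely many $V_r$, and $c\notin\operatorname{acl}(I)$.

*Proof.* By Lemmas 4.1 and 4.2, choose $y_0,y_1,\dots\in Y$ such that no other atom contains two of them. In particular, their cuts are distinct. A vertex adjacent to $\kappa+1$ of them lies in $Y$, since otherwise it would lie in $\kappa+1$ atoms.

Put $\bar y=(y_0,\dots,y_\kappa)$ and $\bar z=(y_{\kappa+1},y_{\kappa+2})$. For $\sigma,\tau\in\operatorname{Aut}(\mathcal U/I)$, every entry of $\sigma\bar y$ is adjacent to every entry of $\tau\bar z$ exactly when $\sigma Y=\tau Y$. By Lemma 5.1, a formula $R$ over $I$ expresses this condition.

On realizations of $\operatorname{tp}(\bar y/I)$ and $\operatorname{tp}(\bar z/I)$ we therefore have
$$R(x,z)\wedge R(x',z)\wedge R(x',z')\ \rightarrow\ R(x,z').$$
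By compactness, conjoin formulas from these two types to $R$ so that the implication holds everywhere. Then any two fibres of $R$ that meet are equal. The canonical parameter of $R(\bar y,\mathcal U)$ is the required code.

Finally, choose $r$ with $Y\cap V_r\ne\emptyset$. The conjugates of $Y$ over $I$ are proper and cover $V_r$. By Lemma 4.1 there are infinitely many of them. ∎

**Theorem 5.3.** If $d$ is admissible, $v$ is a vertex, and $\operatorname{acl}(Id)\cap\operatorname{acl}(Iv)=\operatorname{acl}(I)$, then $v$ inserts over $d$.

*Proof.* Otherwise $v$ lies in some $Y\in\operatorname{At}(d)$. This proper atom has finitely many conjugates over $Id$ by Lemma 4.3, and over $Iv$ by Lemma 4.2. Its code contradicts the hypothesis. ∎

## 6. Bounded bases

Let $C\subseteq B$ be finite. Call $C$ a *base* for $a$ over $B$ if every $a'\equiv_Ca$ that is free from $B$ over $C$ satisfies $a'\equiv_Ba$. Call it an *$S$-base* if the same conclusion follows from $a'\equiv_Ca$ and the weaker condition
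$$\operatorname{acl}_S(a'C)\cap\operatorname{acl}_S(bC)\subseteq\operatorname{acl}(C)\quad\text{for all }b\in B^m.\tag{1}$$

**Proposition 6.1.** For every $\ell$ there are $k$ and a finite $S$ such that every $a\in M^\ell$ has an $S$-base of size at most $k$ over every finite $B$.

*Proof.* Suppose not. Let $S_n$ be increasing finite sets exhausting the sorts. Choose $(a_n,B_n)$ with no $S_n$-base of size at most $n$.

Name $B_n$ by a predicate $P$, and let $(M^*,A,a)$ be a nonprincipal ultraproduct of the structures $(M,B_n,a_n)$. Work in a monster extension $(\mathcal U,P)$. The symbols acl and $\equiv$ still refer to the original language.

For $|y|=m$, let $\operatorname{Cert}_S(a,d,e;y)$ be the following formula of the original language:
$$\forall x\,\Big[\big(x\equiv_ea\ \wedge\ \operatorname{acl}_S(xd)\cap\operatorname{acl}_S(yd)\subseteq\operatorname{acl}(e)\big)\rightarrow x\equiv_ya\Big].$$

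*Claim.* Let $q(y)$ be a global type in the expanded language, finitely satisfiable in $A$. There are $S$ and finite tuples $d,e$ from $P$ such that $\operatorname{Cert}_S(a,d,e;y)\in q$ and
$$\operatorname{acl}_S(ad)\cap\operatorname{acl}(P)\subseteq\operatorname{acl}(e).\tag{2}$$

Take a Morley sequence of $q$ over $Aa$, indexed by $\mathbb Q\cup\{r\}$ with $r$ irrational. It lies in $P$. Let $I$ be its rational part and $b$ its term at $r$.

Suppose $x\equiv_Ia$ and $\operatorname{acl}(Ix)$ avoids $\operatorname{acl}(Ib)\setminus\operatorname{acl}(I)$. Then $b$ inserts over $x$, by Theorem 5.3, or trivially if $I$ is constant. Hence $x\equiv_ba$.

By compactness, there are $S$ and a finite $d$ from $I$ such that $x\equiv_ba$ already follows if $x\equiv_da$ and $\operatorname{acl}_S(xd)$ avoids $\operatorname{acl}_S(bd)\setminus\operatorname{acl}(I)$. Choose a finite $e_0\supseteq d$ from $I$ with $\operatorname{acl}_S(bd)\cap\operatorname{acl}(I)\subseteq\operatorname{acl}(e_0)$. For any term $b'$ of $I$ we then have
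$$\operatorname{Cert}_S(a,d,e_0;b)\quad\text{and}\quad\operatorname{acl}_S(bd)\cap\operatorname{acl}_S(b'd)\subseteq\operatorname{acl}(e_0).\tag{3}$$

Choose $b'$ after $b$ but before all the terms used in $e_0$ that come after $b$. The type of those later terms, over $Aa$ and the Morley sequence up to $b'$, is finitely satisfiable in $A$. Replace them in $d,e_0$ by tuples from $A$, preserving (3). Now $(b,b')$ is a Morley sequence of $q$ over $Aade_0$.

Since $\operatorname{acl}_S(ad)$ is finite, some finite $e\supseteq e_0$ from $P$ satisfies (2). Let $(c_i)_{i<\omega}$ be a Morley sequence of $q$ over $Aae$. By (3), each $c_i$ satisfies $\operatorname{Cert}_S(a,d,e_0;y)$, and the sets $\operatorname{acl}_S(c_id)\setminus\operatorname{acl}(e_0)$ are pairwise disjoint.

One of these sets misses the finite set $\operatorname{acl}_S(e)$. For that $i$, the hypothesis of $\operatorname{Cert}_S(a,d,e;c_i)$ implies the hypothesis of $\operatorname{Cert}_S(a,d,e_0;c_i)$. Thus $\operatorname{Cert}_S(a,d,e;c_i)$ holds, proving the claim.

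The global types finitely satisfiable in $A$ form a compact space. So finitely many triples $(S^i,d_i,e_i)$ from the claim suffice for all of them. Let $z$ concatenate the $d_i,e_i$, and put
$$\chi(y;a,z)=\bigvee_i\operatorname{Cert}_{S^i}(a,d_i,e_i;y).$$
This formula holds on all of $A^m$.

Take $p,t$ from Fact 2.3 for $\chi$, and put $k=t|z|$. Call a tuple $z'=(d_i',e_i')_i$ from $P$ *good* if
$$\operatorname{acl}_{S^i}(ad_i')\cap\operatorname{acl}(u)\subseteq\operatorname{acl}(e_i')\quad\text{for all }i\text{ and all }u\in P^k.$$
Goodness is first-order, and $z$ is good by (2).

By elementarity, any $p$ members of $A^m$ satisfy a common $\chi(y;a,z')$ with $z'$ good and in $A$. By Łoś's theorem, the same holds for almost all $(a_n,B_n)$. For such $n$, Fact 2.3 gives $t$ good tuples whose instances cover $B_n^m$. Let $C$ be their union, so $|C|\le k$, and let $S=\bigcup_iS^i$.

Suppose $a'\equiv_Ca_n$ satisfies (1), and let $b\in B_n^m$. Some $\operatorname{Cert}_{S^i}(a_n,d_i',e_i';b)$ holds with parameters from one of these good tuples. Then
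$$\operatorname{acl}_{S^i}(a'd_i')\cap\operatorname{acl}_{S^i}(bd_i')\subseteq\operatorname{acl}_{S^i}(a'd_i')\cap\operatorname{acl}(C)\subseteq\operatorname{acl}(e_i').$$
The second inclusion uses goodness and $a'\equiv_Ca_n$. Hence $a'\equiv_ba_n$.

As arities are at most $m$, we get $a'\equiv_{B_n}a_n$. So $C$ is an $S$-base, a contradiction for large $n$. ∎

**Corollary 6.2.**

1. If $C$ is a base for $a$ over $B$, then $a$ is free from $B$ over $C$, and every $C'$ with $C\subseteq C'\subseteq B$ is also a base.
2. Imaginaries of a fixed sort have bases of bounded size. In particular, if such an imaginary is algebraic over a finite $B$, it is algebraic over a subset of $B$ of bounded size.

*Proof.* (1) Some realization of $\operatorname{tp}(a/C)$ is free from $B$ over $C$, and it has the same type as $a$ over $B$. The second assertion now follows from transitivity.

(2) Write $c=f(a)$, where $f$ is the quotient map, and take a base $C$ for $a$ over $B$. Let $c'\equiv_Cc$ be free from $B$ over $C$. Choose $a'$ with $a'c'\equiv_Cac$ and with $a'$ free from $Bc'$ over $Cc'$. Then $a'$ is free from $B$ over $C$. So $a'\equiv_Ba$ and $c'\equiv_Bc$. The last assertion follows from (1), whose proof applies to imaginaries. ∎

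Proposition 6.1 and Corollary 6.2(1) prove **Theorem C**.

## 7. Proof of Theorem A

Take $k,S$ from Proposition 6.1 for $\ell=1$, with the home sort included in $S$.

### Finite boundedness

Let $F$ be a finite structure with $|F|>m(2k+1)$, all of whose proper substructures embed in $M$. We show that $F$ embeds in $M$.

Fix $x\in F$ and identify $B=F\setminus\{x\}$ with a subset of $M$. For each $b\in B$, homogeneity gives $a_b\in M$ realizing the quantifier-free type of $x$ over $B\setminus\{b\}$. Choose a base $C_b$ for $a_b$ over $B\setminus\{b\}$, with $|C_b|\le k$.

The digraph with edges from $b$ to the members of $C_b$ has outdegree at most $k$. Its underlying graph is therefore $(2k+1)$-colourable. Choose distinct $b_1,\dots,b_m$ of one colour. Then $C=\bigcup_jC_{b_j}$ contains none of the $b_j$.

All the $a_{b_j}$ have the same type over $C$. Let $a$ realize this type and be free from $B$ over $C$. By Corollary 6.2(1),
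$$a\equiv_{B\setminus\{b_j\}}a_{b_j}\quad\text{for every }j.$$
An atomic formula involving $x$ mentions at most $m-1$ elements of $B$, so it omits some $b_j$. Hence $x\mapsto a$ embeds $F$ in $M$.

Thus there are finitely many minimal forbidden structures. They determine $M$ by Fraïssé's theorem, which gives countability. The universal axioms and one-point extension axioms for the age form a recursive axiomatization of the complete theory $T$, which gives decidability. ∎

### Quasi-finite axiomatizability

Let $s$ bound $|\operatorname{acl}_S(aC)|$ for singletons $a$ and $|C|\le k$. Put $n=k+m+s+2$. Fix formulas isolating the finitely many types of tuples of length at most $n$ in the sorts $S$, and call these formulas *labels*.

One sentence of $T$ can say that these sorts and labels are well defined, and that the following hold.

- **(a)** Each tuple of length at most $n$ has exactly one label. Labels are compatible with atomic formulas and with selecting or rearranging coordinates.
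- **(b)** Every one-variable extension of the label of a tuple of length less than $n$ is realized over that tuple.
- **(c)** Each such extension that is algebraic in $T$ has the same finite number of realizations as in $M$.
- **(d)** The minimal forbidden structures do not embed.

Add schemes saying that each nonalgebraic extension in (b) has infinitely many realizations. Let $N$ satisfy these axioms. For short tuples in $N$, "algebraic" will mean algebraic according to the label.

*Claim.* Let $u$ be a tuple in $N$. Let $\tau(\bar c,u)$ be a label extending that of $u$, with $|\bar c|+|u|\le k+s$ and no $c_i$ algebraic over $u$. Then $\tau$ has a realization over $u$ avoiding any given finite set $W$.

Induct on $|\bar c|$. Choose $i$ for which $J=\{j:c_j\in\operatorname{acl}(uc_i)\}$ is minimal under inclusion. Then each $c_j$ with $j\in J$ is interalgebraic with $c_i$ over $u$.

By (c) and the schemes, choose $c_i'$ with the required label over $u$ and not algebraic over $uw$ for any $w\in W$. By induction, realize the coordinates outside $J$ over $uc_i'$, avoiding $W$. Complete the tuple using (b). No coordinate in $J$ lies in $W$, by the choice of $c_i'$. This proves the claim.

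Now let $B$ be a finite subset of the home sort of $N$. By (d), identify $B$ with a subset of $M$. Given $a\in M$, we must realize its quantifier-free type over $B$ in $N$.

Take an $S$-base $C$ for $a$ over $B$ with $|C|\le k$, and let $\bar c$ enumerate $\operatorname{acl}_S(aC)\setminus\operatorname{acl}(C)$. Let $W$ be the finite set of elements of $N$, in the sorts $S$, that are algebraic over $Cb$ for some $b\in B^m$. By the claim and (b), there are $a',\bar c'$ in $N$ such that $a'\bar c'C$ has the label of $a\bar cC$ and $\bar c'$ avoids $W$.

Embed $Ba'$ in $M$ over $B$, sending $a'$ to $a''$. By (a) and quantifier elimination, this embedding preserves labels. In particular, $a''\equiv_Ca$.

If $a''$ violated (1) for some $b$, then (b) would give an element of $N$ algebraic over both $a'C$ and $bC$, but not over $C$. By (a), this element would be an entry of $\bar c'$. It would also lie in $W$, which is impossible.

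Hence $a''\equiv_Ba$. So $N$ satisfies all the extension axioms, and $N\models T$. ∎

## 8. Proof of Theorem B

The implication (1)⇒(2) is [S4, Theorem 8.3]. The next two propositions give the remaining implications.

**Proposition 8.1.** If $T$ is not distal, then $M^{eq}$ has a definable strongly minimal set.

*Proof.* By the definition of distality [S1], some sequence $I$ has adjacent vertices in distinct cuts. They share a proper atom $Y$. Let $c$ be its code and put $\pi=\operatorname{tp}(c/I)$. The realizations of $\pi$ correspond bijectively to the conjugates of $Y$ over $I$.

*Step 1. If $Y\cap V_r$ is nonempty, it is not covered by finitely many atoms other than $Y$ and $V_r$.*

Take $v\in Y\cap V_r$. Choose independent $v_1,\dots,v_\kappa$, one in each atom through $v$, with $v_1\in Y$ and $v_2\in V_r$. Apply (P3) with $F=\{v_1,v_2\}$ and $F'=\{v_3,\dots,v_\kappa\}$.

Every $\sigma_j$ preserves $V_r$. Every $\sigma_jY$ contains $v_1$, so after passing to a subsequence these atoms are all equal. The vertices $\sigma_0^{-1}\sigma_jv$ then lie in $Y\cap V_r$, and any other atom contains at most one of them. This proves Step 1, which also applies to the conjugates of $Y$ over $I$.

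*Step 2. The type $\pi$ has at most $\kappa$ nonalgebraic global extensions.*

Otherwise there are disjoint sets $X_0(d),\dots,X_\kappa(d)$, definable over a tuple $d$, each containing infinitely many realizations of $\pi$.

Fix $n$, distinct cuts $r_1,\dots,r_n$ met by $Y$, and independent $u_i\in V_{r_i}$. Let $K_i$ be the set of realizations of $\pi$ whose atoms contain $u_i$. Then $|K_i|\le\kappa$.

Given $f:\{1,\dots,n\}\to\{0,\dots,\kappa\}$, choose distinct $c_i\in X_{f(i)}(d)$ realizing $\pi$, with corresponding atoms $Y_i$. By Step 1, successively choose $v_i\in Y_i\cap V_{r_i}$ outside all the other $Y_j$ and outside all atoms through earlier choices.

The $v_i$ are independent, so (P2) gives an automorphism over $I$ sending each $v_i$ to $u_i$. The image $d_f$ of $d$ satisfies
$$X_{f(i)}(d_f)\cap K_i\ne\emptyset\quad\text{for every }i.$$

One trace of $\kappa+1$ disjoint sets on $\bigcup_iK_i$ can serve at most $\kappa^n$ functions $f$. We obtain at least $((\kappa+1)/\kappa)^n$ traces on a set of at most $\kappa n$ points. For large $n$, this contradicts NIP by the Sauer–Shelah lemma.

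*Step 3. Passing to a definable set.*

Since $\pi$ is nonalgebraic, adding one formula gives a partial type $\pi'$ with exactly one nonalgebraic global extension. Every definable set thus meets $\pi'(\mathcal U)$ in a finite or cofinite subset.

Let $k$ bound the size of bases for the sort of $c$. Up to equivalence, there are finitely many formulas $\varphi(x,z)$ with $z$ a real tuple of length $2k$. By compactness, there is an infinite definable $D\supseteq\pi'(\mathcal U)$ in which every instance of these formulas is finite or cofinite.

Let $B$ be finite and contain the parameters of $D$. Take $c_1,c_2\in D\setminus\operatorname{acl}(B)$. By Corollary 6.2, they have a common base $C\subseteq B$ with $|C|\le2k$. The choice of $D$ gives $c_1\equiv_Cc_2$. Both are free from $B$ over $C$, so $c_1\equiv_Bc_2$.

Hence $D$ is strongly minimal. By $\omega$-categoricity, a conjugate of $D$ is defined over $M$. ∎

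**Proposition 8.2.** If $M^{eq}$ has a definable strongly minimal set $D$, then $T$ is not finitely axiomatizable.

*Proof.* Let $D$ be defined over a finite $e\subseteq M$, and suppose $T$ is finitely axiomatizable. By compactness, there is $n$ such that any substructure of $M$ realizing all 1-types over its subsets of size at most $n$ is a model of $T$.

Let $B$ be finite, and consider the types over $B$ extending a given 1-type over at most $n$ elements of $B$. Viewed as sets of atomic formulas, they form a system of uniformly bounded VC-dimension. By Fact 2.4, one of them is isolated by its restriction to at most $K$ elements of $B$, where $K$ depends only on $T$ and $n$.

We can therefore build $B_0=e$ and $B_{i+1}=B_i\cup\{a_i\}$ so that $N=\bigcup_iB_i$ is a model of $T$ and each $\operatorname{tp}(a_i/B_i)$ is isolated over at most $K$ elements.

Suppose that at some step $B=B_i$, $a=a_i$, there is
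$$c\in D\cap\big(\operatorname{acl}(Ba)\setminus\operatorname{acl}(B)\big).$$
By Corollary 6.2(2), choose $C\subseteq B$ of size bounded independently of $i$, containing $e$ and the isolating set, with $c\in\operatorname{acl}(Ca)$. The set $D\cap\operatorname{acl}(Ca)$ has bounded size. The same corollary gives $C'$ of bounded size with $C\subseteq C'\subseteq B$ and
$$D\cap\operatorname{acl}(Ca)\cap\operatorname{acl}(B)\subseteq\operatorname{acl}(C').\tag{4}$$
Let $R$, independent of $i$, bound $|D\cap\operatorname{acl}(C')|$.

If $|D\cap\operatorname{acl}(B)|>R$, choose $c'\in D\cap\operatorname{acl}(B)$ outside $\operatorname{acl}(C')$. Strong minimality gives $c'\equiv_{C'}c$. Choose $a'$ with $a'c'\equiv_{C'}ac$. By isolation, $a'\equiv_Ba$, so (4) holds with $a'$ in place of $a$. But $c'$ violates it.

Thus the finite sets $D\cap\operatorname{acl}(B_i)$ stop growing once their size exceeds $R$, and $D\cap\operatorname{acl}(N)$ is finite. However, $N\prec M$ by quantifier elimination, so $D$ has infinitely many points in $N^{eq}$. This is a contradiction. ∎
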